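\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{Res}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\title{Non-existence of energy minimizing multivortices in the type II Ginzburg--Landau model and applications to the first critical field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{center}
\noindent{\sc abstract}. For the magnetic Ginzburg--Landau (abelian Higgs) energy on the plane, with any coupling constant $\lambda>1$, we prove that the infimum in degree $n$ is $|n|$ times the energy of the symmetric vortex of degree one, and that it is not achieved when $|n|\geq2$. This settles the non-existence conjecture of Jaffe and Taubes for minimizers in the whole type II range. As an application, we obtain Abrikosov's formula for the first critical field.

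\bigskip
{\bf AMS subject classification:} 35Q56, 49J10, 49K10, 58E15.
\end{center}
\tableofcontents

\section{Introduction}\label{s1}
This paper is about minimizers of prescribed degree for the Ginzburg--Landau energy of a type II superconductor filling the plane. A minimizing sequence may lose compactness by breaking into pieces that move apart, and the question is whether two or more vortices can ever do better by staying together. We show that they cannot: the infimum is reached only in the limit, by unit vortices at infinite distance from one another. Since distant vortices interact exponentially weakly, a lower bound proving this can afford no loss at all. We obtain one by comparing an arbitrary configuration with the unit vortex along the level sets of a distance function built from the configuration itself.

\subsection{The energy and existence of minimizers}
For $\phi:\R^2\to\mathbb C$ and $A:\R^2\to\R^2$ put $D\phi=\nabla\phi-iA\phi$, $B=\curl A$, and
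\[
\E(\phi,A):=\int_{\R^2}|D\phi|^2+B^2+\frac\lambda4(1-|\phi|^2)^2 .
\]
The number $\lambda>0$ is the coupling constant. The ranges $\lambda<1$ and $\lambda>1$ are called type I and type II.

\begin{Def}
A \textbf{configuration} is a smooth pair $(\phi,A)$ of finite energy with $|\phi|\to1$ at infinity. Its \textbf{degree} is the winding number of $\phi$ on large circles. We write $E_\lambda(n)$ for the infimum of $\E$ over configurations of degree $n$.
\end{Def}

For every $\lambda>0$ there is a smooth critical point of $\E$ which in polar coordinates has the form
\begin{equation}\label{vortex}
\phi=f(r)e^{i\vartheta},\qquad A=(1-b(r))\,d\vartheta,
\end{equation}
see Plohr \cite{Pl} and Berger and Chen \cite{BC}. We fix such a solution, with the properties recalled in Section \ref{known}. We call it the \textbf{unit vortex} and denote its energy by $e_\lambda$.

When $\lambda=1$, Bogomol'nyi's identity \cite{Bo} and Taubes' existence theorem \cite{Ta} show that $E_1(n)=2\pi|n|$, with a minimizer for every choice of $|n|$ zeros. For $\lambda>1$ vortices are expected to repel. This is supported by the computations of Jacobs and Rebbi \cite{JR} and by the long range forces found by Speight \cite{Sp}. Jaffe and Taubes \cite[Chapter III]{JT} conjectured in 1980 that for $\lambda>1$ there is no minimizer of degree $|n|\geq2$.

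Two rigorous results are closest to ours. Gustafson and Sigal \cite{GS} proved that the unit vortex is linearly stable, and that the rotationally symmetric solutions of degree $|n|\geq2$ are unstable for all $\lambda>1$. This leaves open the possibility of non-symmetric minimizers. Rivi\`ere \cite{Ri} proved the conjecture in the strongly repulsive limit, that is, for $\lambda$ sufficiently large. To our knowledge the general case has remained open.

\subsection{Main Results}
\begin{Res}[Main]\label{T1}
Let $\lambda>1$. Then $E_\lambda(n)=|n|\,e_\lambda$ for every $n\in\mathbb Z$, and this infimum is achieved if and only if $|n|\leq1$.
\end{Res}

\begin{Res}[Main, quantitative statement]\label{T2}
Let $\lambda>1$. There is a continuous, integrable function $\Psi:[0,\infty)\to[0,\infty)$, positive on $(0,\infty)$ and depending only on $\lambda$, with the following property. If $(\phi,A)$ is a configuration of degree $n\neq0$ and $\Delta$ is the diameter of the zero set of $\phi$, then
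\begin{equation}\label{main}
\E(\phi,A)\geq|n|\,e_\lambda+2\pi(|n|-1)\int_\Delta^\infty\Psi(t)\,dt .
\end{equation}
\end{Res}

The function $\Psi$ is given explicitly in terms of the unit vortex in \eqref{defs}.

\paragraph{Remark:} Nothing is assumed about symmetry, or about the number and the signs of the zeros of $\phi$. The case $|n|=1$ says that the unit vortex is a global minimizer.

\paragraph{Remark:} Allowing Sobolev pairs does not produce minimizers of degree $|n|\geq2$. Such a minimizer would be a weak solution of finite energy, with energy at most $|n|e_\lambda$. By the regularity and decay theorems in \cite{JT} it would be gauge equivalent to a configuration, contradicting \eqref{main}.

\paragraph{Remark:} Our results concern global minimizers. We make no claim about local minimizers, other critical points, or the range $\lambda<1$.

\medskip
The first corollary says that dichotomy, in the sense of Lions \cite{Li}, always takes place.

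\begin{Cor}\label{C1}
Let $\lambda>1$ and $|n|\geq2$. Along every minimizing sequence of degree $n$, the diameter of the zero set of $\phi$ tends to infinity.
\end{Cor}

In an applied magnetic field of strength $h_{\rm ex}$, a configuration of degree $n$ has Gibbs energy $\E-4\pi h_{\rm ex}n$ relative to the superconducting state $(\phi,A)=(1,0)$. The first critical field was obtained by Abrikosov \cite{Ab} by comparing this state with one isolated vortex. The second corollary says that no other configuration enters earlier.

\begin{Cor}[Abrikosov's formula]\label{C2}
Let $\lambda>1$. The superconducting state minimizes the Gibbs energy among configurations of all degrees if and only if $|h_{\rm ex}|\leq e_\lambda/4\pi$.
\end{Cor}

The proof of Theorem \ref{T2} is a calibration argument. It is an extension of Bogomol'nyi's, in which the trial magnetic field depends both on $|\phi|$ and on a distance function $T$ for the metric $|\phi|^2dx^2$. The error term is controlled by the total curvature of the level sets of $T$, hence by the number of components of $\{T<t\}$. This use of parallel curves goes back to Fiala \cite{Fi} and Hartman \cite{Ha}, and in eigenvalue problems to Payne and Weinberger \cite{PW}. Growing sets around vortices is also the idea of the ball constructions of Jerrard \cite{Je} and Sandier \cite{Sa}. Zeros of negative degree are handled by a minimal connection, as in Brezis, Coron and Lieb \cite{BCL}, together with the dual potentials of the assignment problem.

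The calibration works because of the following property of the unit vortex. The functions involved are defined in \eqref{defs0} and \eqref{defs}.

\begin{Res}\label{T3}
Let $\lambda>1$. On $0<r<\infty$ we have
\begin{enumerate}
\item[(I)] $\Psi>0$ and $|\theta|<1$,
\item[(II)] $Y^2\leq(1-\theta^2)(\lambda-\theta^2)$,
\item[(III)] $2(J-\theta f')+Yf^2\geq\Psi$.
\end{enumerate}
\end{Res}

\subsection{Plan of the article}
\begin{enumerate}
\item In Section \ref{s2} we prove Theorem \ref{T2}, assuming Theorem \ref{T3}, and deduce Theorem \ref{T1} and the corollaries.
\item In the Appendix we prove Theorem \ref{T3}. This uses only the differential equations of the unit vortex.
\end{enumerate}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{s2}
From now on $\lambda>1$.

\subsection{Some known facts on the unit vortex}\label{known}
A prime on a function of $r$ denotes $d/dr$. Put
\begin{equation}\label{defs0}
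j=\frac br,\qquad h=-\frac{b'}r,\qquad w=\frac{1-f^2}2,\qquad J=fj .
\end{equation}
Thus $h$ is the magnetic field of the unit vortex, and the Euler--Lagrange equations read
\begin{equation}\label{ode}
f''=-\frac{f'}r+jJ-\lambda wf,\qquad h'=-fJ,\qquad j'=-h-\frac jr .
\end{equation}
We use the following standard facts (\cite{Pl,BC}; see also \cite{GS,JT}).
\begin{itemize}
\item On $(0,\infty)$ we have $0<f<1$, $0<b<1$, $f'>0$ and $b'<0$.
\item The functions $f/r$ and $b$ are smooth functions of $r^2$, with $f'(0)>0$ and $b(0)=1$.
\item The functions $1-f$ and $b$ decay exponentially, together with their derivatives.
\end{itemize}

Define
\begin{equation}\label{defs}
\begin{gathered}
\psi=r\,(J^2-f'^2+\lambda w^2-h^2),\qquad \Psi=\frac\psi f,\qquad \theta=\frac{f'-\Psi/2}{J},\\
t=\int_0^rf(s)\,ds,\qquad Y=-\frac{\theta'}f .
\end{gathered}
\end{equation}
The map $r\mapsto t$ is a bijection of $[0,\infty)$, and $t-r$ is bounded. A dot denotes $d/dt$, so $Y=-\dot\theta$. The functions $f^2,w,h,J,f',\Psi,\theta$ and $t$ are smooth in $r^2$, and $dt/d(r^2)>0$ at the origin. So they are smooth functions of $t\in[0,\infty)$. When we write $\Psi(t)$, $h(t)$ and so on, we mean this parametrization. By Theorem \ref{T3}, $\theta$ and $Y$ are bounded.

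From \eqref{ode} we get
\begin{equation}\label{poh}
J'=jf'-fh-\frac Jr,\qquad \Big(\frac\psi r\Big)'=-\frac2r\,(J^2-f'^2).
\end{equation}

\begin{Lem}\label{ident}
The functions $\Psi$ and $\dot\Psi$ decay exponentially, and
\begin{align}
\dot\Psi f^2+\Psi f'&=f'^2-J^2+\lambda w^2-h^2,\label{i1}\\
\dot\Psi&=JY-\lambda w+\theta h,\label{i2}\\
e_\lambda&=4\pi h(0)-2\pi\int_0^\infty\Psi\,dt.\label{i3}
\end{align}
\end{Lem}
\begin{proof}
The decay is clear from \eqref{defs}. By \eqref{poh}, $\psi'=\psi/r-2(J^2-f'^2)$. This is the right side of \eqref{i1}, and the left side is $(\Psi f)'$.

We differentiate the two expressions $\Psi=\psi/f$ and $\Psi=2(f'-\theta J)$. This gives
\begin{align*}
\Psi'&=\Psi/r-2j(J-\theta f'),\\
\Psi'&=-\Psi/r+2j(J-\theta f')+2f(JY-\lambda w+\theta h).
\end{align*}
Their sum is \eqref{i2}.

Finally $-(hb)'=r(J^2+h^2)$, so $\int_0^\infty(J^2+h^2)r\,dr=h(0)$. Hence
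\[
e_\lambda=2\pi\int_0^\infty(f'^2+J^2+h^2+\lambda w^2)\,r\,dr=4\pi h(0)+2\pi\int_0^\infty\psi'\,r\,dr .
\]
Integrating by parts and using $\psi\,dr=\Psi\,dt$ gives \eqref{i3}.
\end{proof}

\subsection{The calibration}
For $\rho\geq0$ and $t\geq0$ define
\[
H(\rho,t):=h(t)+\theta(t)\,y,\qquad y:=\frac{f(t)^2-\rho^2}2 .
\]
Since $\dot h=-J$ and $\partial_ty=f'$,
\begin{equation}\label{dH}
\partial_\rho H=-\theta\rho,\qquad -\partial_tH=g(\rho,t):=J-\theta f'+Yy .
\end{equation}
Note that $H(0,0)=h(0)$, and that Theorem \ref{T3}(III) says
\begin{equation}\label{gPsi}
2g(0,t)\geq\Psi(t).
\end{equation}

\begin{Lem}[Pointwise inequality]\label{cal}
For all $\rho,t\geq0$ and all $P,\nu\in\R^2$ with $|\nu|\leq1$,
\[
|P|^2-|\theta P+g\nu|^2+\frac\lambda4(1-\rho^2)^2-H^2\;\geq\;\Psi\,P\cdot\nu+\dot\Psi\rho^2 .
\]
\end{Lem}
\begin{proof}
By continuity we may take $t>0$. The difference $Z$ of the two sides is a concave function of $\nu$, so we may take $|\nu|=1$. Write $P=f'\nu+q$. Then
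\[
\theta P+g\nu=J\nu+\theta q+Yy\nu,\qquad \frac{1-\rho^2}2=w+y,\qquad \rho^2=f^2-2y .
\]
So $Z$ is a polynomial of degree two in $(q,y)$. Its constant term vanishes by \eqref{i1}. The coefficient of $q\cdot\nu$ is $2f'-2\theta J-\Psi=0$. The coefficient of $y$ is $2(-JY+\lambda w-\theta h+\dot\Psi)$, which vanishes by \eqref{i2}. What remains is
\[
Z=(1-\theta^2)|q|^2-2\theta Y\,y\,q\cdot\nu+(\lambda-\theta^2-Y^2)\,y^2 .
\]
As $|\theta|<1$, this form is non-negative when $\theta^2Y^2\leq(1-\theta^2)(\lambda-\theta^2-Y^2)$. That is Theorem \ref{T3}(II).
\end{proof}

\paragraph{Remark:} When $\lambda=1$ the same formulas give $\Psi=0$, $\theta=1$ and $H=(1-\rho^2)/2$, which is Bogomol'nyi's choice.

\begin{Def}
A configuration is \textbf{simple} if $|\phi|\leq1$, if $|\phi|=1$ outside a compact set, and if $0$ is a regular value of $\phi$. It then has finitely many zeros $x_k$, with degrees $d_k=\pm1$ whose sum is its degree.
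\end{Def}

\begin{Lem}\label{dual}
Let $(\phi,A)$ be simple and $\rho=|\phi|$. Let $T:\R^2\to[0,\infty)$ be Lipschitz, with $|\nabla T|\leq\rho$ a.e.\ and $T(x)\geq c|x|-C$ for some $c,C>0$. Then
\[
\E(\phi,A)\geq\mathcal I(\rho,T):=4\pi\sum_kd_kH(0,T(x_k))+\int_{\R^2}\Psi(T)\,\nabla T\cdot\nabla\log\rho+\dot\Psi(T)\rho^2 .
\]
\end{Lem}
\begin{proof}
Let $v=\operatorname{Im}(\bar\phi D\phi)/\rho^2$. Then $|D\phi|^2=|\nabla\rho|^2+\rho^2|v|^2$. The field $v$ is locally integrable, is square integrable near infinity, and satisfies
\[
\curl v=2\pi\sum_kd_k\delta_{x_k}-B
\]
in the sense of distributions. The function $\beta=H(\rho,T)$ is Lipschitz. It decays exponentially together with its gradient, because $\rho=1$ outside a compact set. With $\nabla^\perp=(-\partial_2,\partial_1)$ we have pointwise
\[
\rho^2|v|^2+B^2\geq-2\nabla^\perp\beta\cdot v+2\beta B-\frac{|\nabla\beta|^2}{\rho^2}-\beta^2 .
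\]
The first two terms on the right integrate to $4\pi\sum_kd_k\beta(x_k)$. By \eqref{dH}, $\nabla\beta=-\rho(\theta\nabla\rho+g\nu)$ with $\nu=\nabla T/\rho$. Add $|\nabla\rho|^2+\frac\lambda4(1-\rho^2)^2$, apply Lemma \ref{cal} with $P=\nabla\rho$, and integrate.
\end{proof}

\subsection{Distance functions}
In this subsection $\varrho$ is a smooth positive function on $\R^2$, constant outside a compact set, and $\dist$ is the distance of the complete metric $\varrho^2dx^2$. Given distinct points $a_1,\dots,a_M$ and numbers $t_1,\dots,t_M\geq0$, we put
\begin{equation}\label{T}
T(x):=\min_i\big(t_i+\dist(x,a_i)\big),\qquad U_t:=\{T<t\}.
\end{equation}
Thus $U_t$ is the union of the open balls of center $a_i$ and radius $t-t_i$, over the $i$ with $t_i<t$. Let $N(t)\leq M$ be its number of components.

The next lemma is a weighted form of the Fiala--Hartman inequality. We include a proof because the balls start to grow at different times.

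\begin{Lem}[Total curvature of the fronts]\label{GB}
\[
\int_{\R^2}\Psi(T)\,\nabla T\cdot\nabla\log\varrho+\dot\Psi(T)\varrho^2\;\geq\;-2\pi\int_0^\infty\Psi(t)N(t)\,dt .
\]
\end{Lem}
\begin{proof}
For a function $u$ write $\nu_u=\nabla u/|\nabla u|$, with $\nu_u=0$ where $\nabla u=0$. Let $N_u(t)$ be the number of components of $\{u<t\}$.

\emph{Step 1: smooth functions.} Let $u\geq0$ be smooth, with bounded first and second derivatives and with $u\geq c|x|-C$. The integral of $\operatorname{div}(\Psi(u)\nabla u)$ vanishes. Where $\nabla u\neq0$ we have
\[
\operatorname{tr}D^2u=D^2u(\nu_u,\nu_u)+|\nabla u|\operatorname{div}\nu_u ,
\]
and $D^2u=0$ a.e.\ on the critical set. At a regular value $t$, the integral of $\operatorname{div}\nu_u$ over $\{u=t\}$ is $2\pi$ times the Euler characteristic of $\{u\leq t\}$. This is at most $2\pi N_u(t)$. Since $\Psi\geq0$, the coarea formula gives
\begin{equation}\label{GBu}
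\int_{\R^2}\Psi(u)\,D^2u(\nu_u,\nu_u)+\dot\Psi(u)|\nabla u|^2\geq-2\pi\int_0^\infty\Psi N_u\,dt .
\end{equation}

\emph{Step 2: rounding the vertices.} For small $\delta>0$ let $\zeta(s)=(s^2+\delta^2)/2\delta$ for $s\leq\delta$ and $\zeta(s)=s$ for $s\geq\delta$. Put
\[
S=\min_i\big(t_i+\zeta(\dist(\cdot,a_i))\big).
\]
A Riemannian distance function is semiconcave away from its base point \cite{MM}, here uniformly at infinity, and its square is smooth near that point. So $S$ is Lipschitz and $D^2S\leq C_\delta I$ in the sense of distributions.

For all but finitely many small $\delta$, the $i$th term at $a_i$ is either strictly smaller than all the others or strictly larger than $S(a_i)$. Let $\Sigma$ be the set of the $a_i$ of the first kind. Near each point of $\Sigma$, $S$ is smooth with a non-degenerate minimum. Outside any neighborhood of $\Sigma$, $|\nabla S|$ is bounded below a.e.\ by a positive constant.

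\emph{Step 3: mollification creates no new minima.} Let $u_\sigma=S*G_\sigma$, where $G_\sigma=\sigma^{-2}G(\cdot/\sigma)$ and $G$ is a standard mollifier, positive exactly on the open unit disk. Suppose that $u_\sigma$ has local minima $x_\sigma$ which stay away from $\Sigma$ along a sequence $\sigma\to0$. A subsequence of
\[
\sigma^{-1}\big(S(x_\sigma+\sigma\,\cdot)-S(x_\sigma)\big)
\]
converges locally uniformly to a concave function $S_\infty$. By semiconcavity the gradients converge a.e., so $|\nabla S_\infty|\geq c>0$ a.e. At the origin $S_\infty*G$ has zero gradient and non-negative Hessian. By concavity, the second property forces $S_\infty$ to be affine on the unit disk. The first then forces it to be constant there, a contradiction.

So for small $\sigma$ the local minima of $u_\sigma$ are close to $\Sigma$. By strict convexity there is at most one near each point of $\Sigma$. Every component of $\{u_\sigma<t\}$ contains a local minimum, so $N_{u_\sigma}\leq M$. Two points of $\Sigma$ joined by a path in $\{S<t\}$ are joined in $\{u_\sigma<t\}$ for small $\sigma$. Therefore
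\[
\limsup_{\sigma\to0}N_{u_\sigma}(t)\leq N_S(t)\qquad\text{for }t\notin S(\Sigma).
\]

\emph{Step 4: limits.} Since $\nabla S\in BV_{loc}$, we have $\nabla u_\sigma\to\nabla S$ and $D^2u_\sigma\to D^2_{ac}S$ a.e., where $D^2_{ac}S$ is the density of the absolutely continuous part. Also $D^2u_\sigma\leq C_\delta I$. By Fatou's lemma on both sides, \eqref{GBu} holds for $S$, with $D^2_{ac}S$ as the Hessian.

Let $s_i=\dist(\cdot,a_i)$. Almost everywhere on the set where the $i$th term equals $S$ we have $|\nabla S|=\varrho\,\zeta'(s_i)$. Taking approximate derivatives, we get there
\[
D^2_{ac}S(\nu_S,\nu_S)=\nabla S\cdot\nabla\log\varrho+\varrho^2\zeta''(s_i).
\]
Outside the balls $\{s_i\leq\delta\}$ we have $S=T$, and the integrand is the one in the statement. These balls have area $O(\delta^2)$, and on them the integrand is $O(1/\delta)$. Finally $N_S\leq M$, and $N_S(t)=N(t)$ unless $t\in[t_i,t_i+\delta]$ for some $i$. Letting $\delta\to0$ proves the lemma.
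\end{proof}

We now choose the starting times $t_i$, in such a way that no component of $U_t$ loses its positive charge.

\begin{Lem}[Choice of the starting times]\label{match}
Let $n\geq1$ and $l\geq0$. Let $a_1,\dots,a_{n+l}$ and $c_1,\dots,c_l$ be distinct points, forming a set of diameter $\Delta_\varrho$ for $\dist$. There are $t_i\geq0$, at least one of them zero, such that, with $T$ as in \eqref{T} and
\[
\mathcal D(t):=\#\{i:a_i\in U_t\}-\#\{k:c_k\in U_t\},
\]
the following hold.
\begin{enumerate}
\item[(i)] $\mathcal D(t)\geq n$ and $\mathcal D(t)\geq N(t)$ for all $t>0$.
\item[(ii)] $\mathcal D(t)=n$ and $N(t)=1$ for all $t>\Delta_\varrho$.
\end{enumerate}
\end{Lem}
\begin{proof}
Assign to the $c_k$ distinct partners $a_{\pi(k)}$ so that $\sum_k\dist(c_k,a_{\pi(k)})$ is minimal. Call the $n$ remaining points $a_i$ \emph{roots}. Form a directed graph with the following edges:
\begin{itemize}
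\item $a_i\to c_k$, of cost $\dist(a_i,c_k)$, for all $i$ and $k$;
\item $c_k\to a_{\pi(k)}$, of cost $-\dist(c_k,a_{\pi(k)})$, for all $k$.
\end{itemize}
Exchanging partners along a simple cycle, or along a simple path from a root to some $a_i$, gives another assignment. It changes the sum by the cost of that cycle or path. By minimality all these costs are non-negative.

Let $t_i\geq0$ be the least cost of a path from a root to $a_i$, so that $t_i=0$ at the roots. Call \emph{depth} of $a_i$ the least number of edges of such a cheapest path. The least cost of a path from a root to $c_k$ is $T(c_k)$. Since only one edge enters $a_{\pi(k)}$,
\[
t_{\pi(k)}+\dist(a_{\pi(k)},c_k)=T(c_k).
\]
So if $c_k\in U_t$, then $c_k$ lies in the ball around its partner, and the two are in the same component of $U_t$.

Call $a_i\in U_t$ \emph{free} if it is not the partner of a point $c_k\in U_t$. We have just shown that $\mathcal D(t)$ is the number of free points. The roots are free, so $\mathcal D(t)\geq n$.

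Let $\mathcal C$ be a component of $U_t$. Among the $a_i\in\mathcal C$ with $t_i<t$, choose one of least depth. We claim that it is free. Otherwise $i=\pi(k)$ with $c_k\in\mathcal C$. The point $a_{i'}$ preceding $c_k$ on a cheapest path to $a_i$ with fewest edges has smaller depth, and
\[
t_{i'}+\dist(a_{i'},c_k)=T(c_k)<t .
\]
So $a_{i'}\in\mathcal C$ and $t_{i'}<t$, a contradiction. Hence $\mathcal D(t)\geq N(t)$.

For $t>\Delta_\varrho$ the ball around a root contains all the points, which gives (ii).
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Replacing $(\phi,A)$ by $(\bar\phi,-A)$ if necessary, we assume $n\geq1$.

\emph{Reduction to simple configurations.} Given $\sigma>0$, choose a smooth concave non-decreasing function $F$ with $F(\rho)=(1+\sigma)\rho$ near $0$ and $F=1$ on a neighborhood of $[1,\infty)$. Then
\[
0\leq F'\leq1+\sigma,\qquad \min(\rho,1)\leq F(\rho)\leq\min((1+\sigma)\rho,1).
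\]
Replacing $\phi$ by $F(|\phi|)\phi/|\phi|$ keeps the zeros and the degree, and multiplies the energy by at most $(1+\sigma)^2$. It also makes $|\phi|\leq1$, with equality outside a compact set.

Next subtract from $\phi$ a small regular value times a cutoff function, which is supported in $\{|\phi|<1/2\}$ and equal to $1$ near the zero set. The result is simple. Its energy changes arbitrarily little, and its zeros are arbitrarily close to the old zero set. The right side of \eqref{main} is continuous and non-increasing in $\Delta$, so it suffices to treat simple configurations.

\emph{The estimate.} Let $(\phi,A)$ be simple and $\rho=|\phi|$. For $0<\sigma\leq1$ put $\varrho_\sigma=(\rho^2+\sigma^2)^{1/2}$. Apply Lemma \ref{match} to this metric, taking for the $a_i$ the zeros of degree $1$ and for the $c_k$ the zeros of degree $-1$. Call $T_\sigma$ the resulting function. The zero set has diameter at most $\Delta_\sigma:=(1+\sigma^2)^{1/2}\Delta$ in this metric.

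By \eqref{dH}, $H(0,s)=h(0)-\int_0^sg(0,t)\,dt$. Moreover the zeros with $T_\sigma\geq t$ have total degree $n-\mathcal D(t)$. Therefore
\[
\sum_kd_kH(0,T_\sigma(x_k))=n\,h(0)+\int_0^\infty g(0,t)\,(\mathcal D(t)-n)\,dt .
\]
We use Lemma \ref{GB} and \eqref{i3}, then \eqref{gPsi} together with $\mathcal D\geq n$, and then the rest of Lemma \ref{match}:
\begin{align*}
\mathcal I(\varrho_\sigma,T_\sigma)
&\geq n\,e_\lambda+\int_0^\infty\big[4\pi g(0,t)(\mathcal D-n)+2\pi\Psi\,(n-N)\big]\,dt\\
&\geq n\,e_\lambda+2\pi\int_0^\infty\Psi\,(\mathcal D-N)\,dt\\
&\geq n\,e_\lambda+2\pi(n-1)\int_{\Delta_\sigma}^\infty\Psi\,dt .
\end{align*}

The functions $T_\sigma$ are uniformly Lipschitz, and each vanishes at some zero of $\phi$. They satisfy $T_\sigma\geq|x|-C$ uniformly, because $\varrho_\sigma\geq1$ outside a fixed disk. Along a sequence $\sigma\to0$ they converge locally uniformly to a function $T$, and the gradients converge weakly-$*$ in $L^\infty$. In particular $|\nabla T|\leq\rho$ a.e.

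Since the zeros are non-degenerate, $\nabla\log\rho$ is integrable, and $\nabla\log\varrho_\sigma\to\nabla\log\rho$ in $L^1$ by dominated convergence. Hence $\mathcal I(\varrho_\sigma,T_\sigma)\to\mathcal I(\rho,T)$. Lemma \ref{dual} now gives \eqref{main}. \qed

\subsection{Proof of Theorem \ref{T1} and of the corollaries}
Theorem \ref{T2} gives $E_\lambda(n)\geq|n|e_\lambda$. It also shows that each configuration with $|n|\geq2$ has energy strictly larger than $|n|e_\lambda$.

For the upper bound, cut off $1-f$ and $b$ between $r=R-1$ and $r=R$. This gives a configuration $(\phi_R,A_R)$ of degree one, equal to $(e^{i\vartheta},d\vartheta)$ for $r\geq R$, whose energy tends to $e_\lambda$ as $R\to\infty$. If $y_1,\dots,y_n$ are at mutual distance larger than $2R$, the pair
\[
\Big(\prod_k\phi_R(\cdot-y_k),\ \sum_kA_R(\cdot-y_k)\Big)
\]
has degree $n$ and energy $n\,\E(\phi_R,A_R)$. Negative degrees follow by conjugation. So $E_\lambda(n)=|n|e_\lambda$. For $|n|\leq1$ the infimum is achieved by $(1,0)$, by the unit vortex, or by its conjugate. This proves Theorem \ref{T1}.

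Corollary \ref{C1} follows from \eqref{main}. Corollary \ref{C2} holds because the infimum of the Gibbs energy in degree $n$ is $|n|e_\lambda-4\pi h_{\rm ex}n$. \qed

\section{Appendix: Proof of Theorem \ref{T3}}
All functions are considered on $0<r<\infty$. Put $\varepsilon=\lambda-1>0$ and
\begin{gather*}
p=\frac{f'}J,\qquad m=1+p,\qquad d=1-p,\qquad Q=md=1-p^2,\\
\omega=fJ,\qquad z=\frac hj,\qquad \eta=\frac hJ=\frac zf,\qquad X=\frac wJ,\\
a=\frac1r-j=\frac{1-b}r,\qquad \chi=\frac1r-pj=a+dj,\qquad K=\lambda w-ph .
\end{gather*}
The function $p$ is positive and smooth in $r^2$, with $p(0)=1$. From \eqref{ode} and \eqref{poh},
\begin{equation}\label{a1}
\begin{gathered}
w'=-p\omega,\qquad h'=-\omega,\qquad \frac{j'}j=-z-\frac1r,\qquad z'=z^2+\frac zr-f^2,\\
p'=jQ-\frac Kj,\qquad K'=-\varepsilon p\omega-hp'.
\end{gathered}
\end{equation}
Differentiating $jp'=j^2Q-K$ gives
\begin{equation}\label{a2}
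(rJ^2p')'=rJ^2F,\qquad F:=\varepsilon f^2p+2Qj'.
\end{equation}

\begin{Lem}\label{L1}
We have $p'<0$, $0<p<1$, $w\leq ph$ and $j^2Q<K\leq\varepsilon w$.
\end{Lem}
\begin{proof}
The function $V=rJ^2p'=r(f''J-f'J')$ tends to $0$ at $0$ and at $\infty$. Suppose that $p'(r_1)\geq0$ for some $r_1>0$. Then $V$ attains its maximum over $[0,r_1]$ at some $r_0>0$, and there $p'\geq0$ and $F\geq0$.

The function $j'=-h-j/r$ is negative and increasing. So $F>0$ wherever $p\geq1$, and $F'>0$ wherever $p<1$ and $p'\geq0$. By \eqref{a2}, $F$ and $V$ are then positive on $(r_0,\infty)$, and $V$ is increasing there. This is impossible, so $p'<0$ and $p<1$.

It follows that $w=\int_r^\infty p\omega\leq ph$, whence $K\leq\varepsilon w$. Finally $K=j^2Q-jp'>j^2Q$.
\end{proof}

In particular $\chi>0$ and $X\leq p\eta$.

\begin{Lem}\label{L2}
We have $\eta<1$, $\ rf(1-\eta^2)<\eta$, and $a\leq f/m$.
\end{Lem}
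\begin{proof}
Wherever $z\geq f$ we have $z'\geq z/r$ and $(z-f)'\geq f\chi>0$. So if $z\geq f$ at one point, this persists and $z\to\infty$. Then $z'\geq z^2-1$ makes $z$ blow up at a finite $r$, which is impossible. Hence $\eta<1$.

Next, $z''=(2z+1/r)z'-z/r^2-2ff'$ is negative wherever $z'\leq0$. So $z'\leq0$ at one point would force $z\to-\infty$. Hence $z'>0$, which is the second inequality.

For the third, $-b'/b=z<f$. Also $rf'/f=pb$ is decreasing, so $f(s)\leq f(r)(s/r)^{p(r)b(r)}$ for $s<r$. Therefore
\[
\frac{2(1-b)}{1+b}\leq\log\frac1b\leq\int_0^rf\leq\frac{rf}{1+pb}.
\]
This gives $a\leq f(1+b)/(2+2pb)$. We conclude because $(1+b)(1+p)\leq2+2pb$.
\end{proof}

\begin{Lem}\label{L3}
We have $w(\lambda w+h)<pmJ^2$.
\end{Lem}
\begin{proof}
From \eqref{ode} and \eqref{poh},
\begin{align*}
(f'J)'&=\omega\big[j^2(1+p^2)-2pj/r-\lambda w-ph\big],\\
(f'^2)'&=\omega\big[2pj^2-2p^2j/r-2p\lambda w\big],\\
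(\lambda w^2+wh)'&=-\omega\big[2p\lambda w+ph+w\big].
\end{align*}
Since $pmJ^2=f'J+f'^2$ and $1/r>j$, Lemma \ref{L1} gives
\[
\big(pmJ^2-w(\lambda w+h)\big)'=\omega\big[m^2j^2-2pmj/r-\varepsilon w\big]\leq\omega\,[j^2Q-\varepsilon w]<0 .
\]
The function in parentheses tends to $0$ at infinity, so it is positive.
\end{proof}

The main term of $-\theta'$ will be
\[
\xi:=-p'-jQ=\frac Kj-2jQ .
\]

\begin{Lem}\label{L4}
We have $\ -\min\big(jQ,\ \varepsilon f^2/(6j)\big)<\xi<\gamma\,d\,f$, where $\gamma=7/4$.
\end{Lem}
\begin{proof}
The bound $\xi>-jQ$ says that $p'<0$. For the other two bounds, let
\[
\Pi=\frac{(r\omega^2)'}{r\omega^2}=4pj-\frac1r-2z .
\]
By \eqref{a1} and \eqref{a2},
\begin{equation}\label{xi}
\xi'+\Pi\xi=Q(4j\chi+5h)-\varepsilon f^2p .
\end{equation}
We use the following observation. Suppose that $\Xi$ is bounded near $0$, and that $\Xi'+\Pi\Xi>0$ wherever $\Xi\leq0$. Then $\Xi>0$ everywhere. Indeed, if $\Xi(r_1)\leq0$, then $r\omega^2\Xi$ is negative and increasing on $(0,r_1)$, although it tends to $0$ at the origin.

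First take $\Xi=\xi+\varepsilon f^2/(6j)$. We have $(f^2/j)'+\Pi f^2/j=(f^2/j)(6pj-z)$, so
\[
\Xi'+\Pi\Xi=Q(4j\chi+5h)-\frac{\varepsilon f^2z}{6j}.
\]
Where $\Xi\leq0$ we have $\varepsilon f^2/(6j)\leq-\xi<jQ$. There the last term is smaller than $Qh$, and the right side is positive.

Now take $\Xi=cf-\xi$ with $c=\gamma d$, and consider a point where $\Xi\leq0$. There
\[
K\geq j(2jQ+cf),\qquad -p'\geq jQ+cf .
\]
By Lemma \ref{L3}, and since $\varepsilon w\geq K$ and $\lambda w+h=K+mh$,
\[
\varepsilon f^2p\geq\frac{K(K+mh)}{mj^2}\geq4j^2Qd+4cdJ+\frac{c^2f^2}m+2Qh+cfz .
\]
Since $\Pi+pj=(5p-1)j-a-2z$, we also have
\[
(cf)'+\Pi cf\geq cf\big((5p-1)j-a-2z\big)+\gamma f(jQ+cf).
\]
We insert these in \eqref{xi} and use $\chi=a+dj$:
\[
-(\Xi'+\Pi\Xi)\leq J\Big[\frac{4Qa}f+3Q\eta-c(3+p)-\gamma Q\Big]+cf^2\Big[\frac af+\eta-\frac cm-\gamma\Big].
\]
By Lemma \ref{L2}, the first bracket is at most $d\,(7+3p-\gamma(4+2p))=-dp/2$, and the second is at most $(2+p-2\gamma)/m$. Both are negative.
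\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Put
\[
\mu=\frac{\Psi}{2J}=\frac\psi{2\omega}=\frac b2\,(Q+\lambda X^2-\eta^2),\qquad L=\lambda X+\eta,\qquad e=\eta(X+\eta).
\]
Then $\theta=p-\mu$. By \eqref{poh}, $\psi/r=2\int_r^\infty J^2Q\,ds/s>0$. So $\Psi>0$ and $\mu>0$. Lemma \ref{L3} says
\begin{equation}\label{XL}
XL<pm .
\end{equation}
As $Q+pm=m$, this gives $2\mu\leq m-e$. Therefore
\begin{equation}\label{th}
1-\theta=d+\mu>0,\qquad m>1+\theta=m-\mu\geq\frac{m+e}2 .
\end{equation}
This proves (I).

From $\psi'=\psi/r-2J^2Q$ we get $\mu'=\mu(2\chi+z)-jQ$, so $-\theta'=\xi+\mu(2\chi+z)$. Introduce
\[
\hat\xi=\frac\xi f,\qquad s=\frac{jQ}f>0 .
\]
By Lemma \ref{L1},
\begin{equation}\label{k}
s<2s+\hat\xi=\frac KJ=\lambda X-p\eta\leq\varepsilon X\leq\varepsilon p\eta .
\end{equation}
Since $2dj/f=2s/m=(K/J-\hat\xi)/m$, we obtain
\begin{equation}\label{Y}
Y=\hat\xi+\mu\,\frac{2\chi+z}f=\frac{1+\theta}m\,\hat\xi+\frac\mu m\Big(L+\frac{2ma}f\Big).
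\end{equation}
In particular $Y>\hat\xi>-s$. Using \eqref{th},
\[
2(J-\theta f')-\Psi+Yf^2=2Jd(1+\theta)+Yf^2\geq Jdm-sf^2=0 .
\]
This proves (III).

It remains to prove (II). Let $\Theta=1-\theta^2=(1+\theta)(d+\mu)$, so that $\lambda-\theta^2=\varepsilon+\Theta$. By \eqref{th}, $\Theta\geq Q/2$. If $Y<0$, then $\hat\xi<Y<0$, and the product of the two lower bounds of Lemma \ref{L4} gives $Y^2\leq\varepsilon Q/6\leq\varepsilon\Theta$.

So let $Y\geq0$. By \eqref{Y}, Lemma \ref{L2} and the Cauchy--Schwarz inequality with weights $d$ and $\mu$,
\[
Y^2\leq\Theta\,(R_1+R_2),\qquad R_1=\frac{(1+\theta)\,\hat\xi_+^2}{m^2d},\qquad R_2=\frac{\mu\,(L+2)^2}{m^2(1+\theta)} .
\]
We must therefore show that
\begin{equation}\label{goal}
\big[R_1-(1+\theta)d\big]+\big[R_2-(1+\theta)\mu\big]\leq\varepsilon .
\end{equation}

\emph{Step 1: splitting $\mu$.} Since $X\leq p\eta$, we have $2\mu\leq bQ(1-\eta^2)+\varepsilon X^2$. By Lemma \ref{L2}, $bQ(1-\eta^2)=s\,rf(1-\eta^2)\leq s\eta$. So we can write $\mu=\mu_1+\mu_2$ with $\mu_1,\mu_2\geq0$ and
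\begin{equation}\label{split}
2\mu_1\leq\min\big(Q(1-\eta^2),\,s\eta\big),\qquad 2\mu_2\leq\varepsilon X^2 .
\end{equation}
Since $\mu_1\leq\mu\leq m/2$ and $\mu_1\leq Q/2$,
\begin{equation}\label{cover}
(1+\theta)\mu=(m-\mu)\mu\geq(m-\mu_1)\mu_1\geq\frac{m^2}2\,\mu_1 .
\end{equation}

\emph{Step 2: the second bracket in \eqref{goal}.} We have $L=\varepsilon X+X+\eta$. From \eqref{XL} and $X\leq p\eta$ we get
\begin{equation}\label{X}
X^2(\varepsilon p+m)\leq p^2m
\end{equation}
and
\[
L^2=\varepsilon XL+\varepsilon X(X+\eta)+(X+\eta)^2\leq\varepsilon pm+\varepsilon pe+me .
\]
Hence
\[
(L+2)^2\leq\Big(1+\frac4{m^2}\Big)(L^2+m^2)\leq\Big(1+\frac4{m^2}\Big)(\varepsilon p+m)(m+e).
\]
Put
\[
\alpha=\frac{p\,(4+m^2)}{m^3}=1-\frac{d^2}{m^3}\in(0,1),\qquad \kappa=\frac{2\alpha}p-\frac{m^2}2\geq0 .
\]
By \eqref{th},
\[
R_2\leq\frac{2\alpha}{pm}\,(\varepsilon p+m)(\mu_1+\mu_2).
\]
By \eqref{split} and \eqref{X}, the terms containing $\mu_2$ contribute at most $\varepsilon\alpha p$. The term $2\alpha\varepsilon\mu_1/m$ is at most $\varepsilon\alpha d(1-\eta^2)$. With \eqref{cover} this gives
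\[
R_2-(1+\theta)\mu\leq\varepsilon\alpha-\varepsilon\alpha d\eta^2+\kappa\mu_1 .
\]
So \eqref{goal} follows from
\begin{equation}\label{goal2}
R_1-(1+\theta)d+\kappa\mu_1\leq\varepsilon\big(\alpha d\eta^2+1-\alpha\big).
\end{equation}

\emph{Step 3: the case $\hat\xi\leq0$.} Here $R_1=0$ and $(1+\theta)d\geq Q/2\geq\mu_1$. By \eqref{split} and \eqref{k}, the left side of \eqref{goal2} is at most
\[
(\kappa-1)_+\,\frac{\varepsilon p\eta^2}2=\varepsilon\eta^2\Big(\alpha-\frac{pm^2}4-\frac p2\Big)_+ .
\]
This is at most $\varepsilon\alpha d\eta^2$, provided that $\alpha\leq m^2/4+1/2$. That inequality is clear if $m^2\geq2$. If $m^2<2$, it is equivalent to $m^3(2-m^2)\leq4(2-m)^2$. This holds because the left side is at most $\frac45(\frac65)^{3/2}<1.1$ and the right side is at least $4(2-\sqrt2)^2>1.3$.

\emph{Step 4: the case $\hat\xi>0$.} By Lemma \ref{L4}, $\hat\xi\leq\gamma d$. Hence
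\[
R_1-(1+\theta)d\leq(1+\theta)\,\hat\xi\Big(\frac\gamma{m^2}-\frac1\gamma\Big)\leq\Gamma\hat\xi,\qquad \Gamma:=\frac2m\Big(d-\frac14\Big)_+ .
\]
Here we used $1+\theta<m$ and $\gamma-m=d-\frac14$. By \eqref{split} and \eqref{k}, the left side of \eqref{goal2} is at most
\[
\Gamma\hat\xi+\frac{\kappa s\eta}2\leq(2s+\hat\xi)\max\Big(\Gamma,\frac{\kappa\eta}4\Big)\leq\varepsilon\max\Big(p\Gamma\eta,\ \frac{\kappa p}4\,\eta^2\Big).
\]

For the second entry, $\kappa p/4=\frac12(\alpha-pm^2/4)$. This is at most $\alpha d$ if $\alpha(2p-1)\leq pm^2/4$, which holds because $2p-1\leq p^2\leq pm^2/4$ and $0<\alpha<1$.

For the first entry we need $p\Gamma\eta\leq\alpha d\eta^2+1-\alpha$. It is enough that $(p\Gamma)^2\leq4\alpha d(1-\alpha)$. This is trivial for $p\geq3/4$. For $p<3/4$ it reads
\[
p\,m^4\Big(d-\frac14\Big)^2\leq(4+m^2)\,d^3 .
\]
Now $0<d-\frac14\leq d^2$, so $(d-\frac14)^2\leq d^3$. Also $pm^4\leq4+m^2$, because
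\[
m^2(pm^2-1)\leq\frac{49}{16}\cdot\frac{83}{64}<4 .
\]
This proves \eqref{goal2}, and with it (II).
\end{proof}

\end{document}
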